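\documentclass[reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{summary}[theorem]{Summary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BSPL}{B\mathrm{SPL}}
\newcommand{\BSTop}{B\mathrm{STop}}
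\newcommand{\BDiff}{B\mathrm{Diff}_\partial}
\newcommand{\mov}{\mathrm{mov}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\eu}{eu}

\title{On four-dimensional PL bundles and the Morlet map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rational Pontryagin classes of an oriented piecewise linear $\R^4$-bundle satisfy $p_2=e^2$ and $p_i=0$ for $i>2$. These relations are known to fail for topological $\R^4$-bundles, and their analogues fail for PL bundles of every larger even rank. It follows that the Morlet map $\BDiff(D^4)\to\Omega^4_0(\Top(4)/O(4))$ is not a rational equivalence, so that smoothing theory fails for the $4$-disc.

The proof uses the $SU(3)$-instantons of charge one on the fibers of a PL sphere bundle. They are cut out by Fredholm maps which depend only continuously on the base, as in Maegawa's approach to the Bauer--Furuta construction, and we integrate over them by a finite-dimensional reduction.
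\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\xi$ be an oriented topological or piecewise linear $\R^{2n}$-bundle. It has an Euler class $e$ and rational Pontryagin classes $p_1,p_2,\dots$. If $\xi$ is a vector bundle, then
\begin{equation}\label{eq:rel}
p_n=e^2,\qquad p_i=0\quad(i>n).
\end{equation}
For $n=1$ every such bundle is a vector bundle. Weiss~\cite{We} discovered that \eqref{eq:rel} fails for large $n$. Galatius and Randal-Williams~\cite{GRW} then proved that
\begin{equation}\label{eq:GRW}
\Q[e,p_1,p_2,\dots]\longrightarrow H^*(\BSTop(2n);\Q)\quad\text{is injective for all }2n\ge4.
\end{equation}
For $2n\ge6$ the space $\Top(2n)/\PL(2n)$ is rationally trivial~\cite{KS}, so the same holds for PL bundles. This leaves the group $\PL(4)$.

The remaining case is tied to a basic question about diffeomorphisms. Smoothing theory provides the \emph{Morlet map}
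\begin{equation}\label{eq:Morlet}
\BDiff(D^d)\xrightarrow{\ \simeq\ }\Omega^d_0(\PL(d)/O(d))\longrightarrow\Omega^d_0(\Top(d)/O(d)).
\end{equation}
The first arrow is an equivalence for every $d$, and the second is an equivalence for $d\ne4$ \cite{BL,KS}. Gauge theory shows that smoothing theory fails for many $4$-manifolds and their families; see~\cite{Ko} for a survey. As far as we know, the case of the disc has remained open. For example, Watanabe's classes~\cite{Wa} in $\pi_*\BDiff(D^4)\otimes\Q$ do not distinguish the two ends of \eqref{eq:Morlet}, because Lin and Xie~\cite{LX} showed that the invariants detecting them depend only on formal smooth structures.

This paper answers both questions.

\begin{main}\label{thm:A}
In $H^*(\BSPL(4);\Q)$ we have $p_2=e^2$ and $p_i=0$ for all $i>2$.
\end{main}

\begin{main}\label{thm:B}
For some $k\in\{1,2,3\}$, the homomorphism
\[
\pi_k\BDiff(D^4)\otimes\Q\longrightarrow\pi_{k+4}(\Top(4)/O(4))\otimes\Q
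\]
is not an isomorphism. In particular, the Morlet map is not a weak equivalence for $d=4$.
\end{main}

We compactify $\xi$ to a PL bundle $E\to B$ with fiber $S^4$. Its fibers are Lipschitz manifolds, so the anti-self-duality equation makes sense on them, as in Donaldson--Sullivan~\cite{DS}. However, the coefficients of the equation jump across walls which move with $b\in B$. The equation is therefore not differentiable in $b$, and the Sard--Smale theorem does not apply to the family.

We work instead over a topological base, following Maegawa~\cite[\S2]{Ma}. He observes that a fiberwise $C^1$ Fredholm map over an arbitrary topological base factors locally as a zero section followed by a topological submersion. This is enough to define a Bauer--Furuta class which is twisted by the index bundle and commutes with base change. In our setting we use a finite-dimensional reduction and its Thom class, in the following argument.

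\begin{summary}
Consider the $SU(3)$-instantons of charge one on the fibers of $E\to B$.
\begin{enumerate}
\item Their moduli space has an equivariant fundamental class relative to $B$.
\item The reducible ones are the $SU(2)$-instantons. A suitably weighted integral over these has degree $\pm1$ over $B$. By base change this can be checked on a single round fiber, so no gluing theory is needed.
\item The link of the reducible locus bounds the irreducible locus. Hence the integral in (2) annihilates the Chern classes of the virtual normal bundle.
\item The virtual normal bundle is an index bundle, and its Chern classes involve all the $p_i(\xi)$. The resulting relations are \eqref{eq:rel}.
\end{enumerate}
\end{summary}

The cobordism argument in (3) goes back to Donaldson~\cite{Do}. The device of realizing one moduli space as the reducible locus of a larger one is familiar from Pidstrigach--Tyurin~\cite{PT}. Step (4) rests on the index theorem of Teleman and Hilsum, which we quote as Theorem~\ref{thm:TH}.

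All our results are rational. The proof of Theorem~\ref{thm:B} does not determine $k$, nor whether it is injectivity or surjectivity that fails.

\subsection{Notations}
Cohomology is \v Cech cohomology with rational coefficients, and $H_G^*$ is Borel cohomology. We write $e$ for the Euler class of $\xi$ and $\eu$ for other Euler classes. We put $\cL(\xi)=\sum_i4^{1-i}L_i(\xi)$, where the $L_i$ are the Hirzebruch classes, and we write $\bar\xi$ for $\xi$ with the opposite orientation. The boundary of the $5$-simplex is identified with the round $S^4$ by radial projection, which is bi-Lipschitz.

We use that $\PL(4)/O(4)$ is $4$-connected \cite{BL,KS}. Thus $\BSPL(4)$ is simply connected, and
\begin{equation}\label{eq:low}
H^2(\BSPL(4))=0,\qquad H^4(\BSPL(4))=\Q e\oplus\Q p_1.
\end{equation}

\section{The instanton class of a PL bundle}

\begin{convention}
Let $\xi$ be an oriented PL microbundle of rank $4$ over a finite complex $B$. By Kuiper--Lashof~\cite{KL}, it is the vertical tangent microbundle along a section $s$ of a PL $S^4$-bundle $\pi\colon E\to B$, and $(E,s)$ is unique up to isomorphism. Let $x\in H^4(E)$ be the Thom class of $s(B)$. For a compact space $S$ over $B$ we have
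\[
H^*(E_S)=H^*(S)\oplus H^*(S)\,x,\qquad x^2=ex,\qquad \pi_!x=1.
\]
We fix finitely many PL trivializations of $(E,s)$ over compact subpolyhedra whose interiors cover $B$, and a subordinate partition of unity $\rho_\alpha$.

Banach bundles and their morphisms are only required to be strongly continuous. The terms \emph{compact}, \emph{Fredholm} and \emph{admissible} are explained in Appendix~\ref{app:B}.
\end{convention}

\subsection{From PL bundles to Fredholm families}

\begin{lemma}\label{lem:measure}
The transition maps $\varphi_b\colon S^4\to S^4$ are uniformly bi-Lipschitz. If $b_n\to b$, then $\varphi_{b_n}\to\varphi_b$ uniformly and $d\varphi_{b_n}\to d\varphi_b$ almost everywhere.
\end{lemma}
\begin{proof}
Only the last claim needs an argument. Choose a triangulation on whose closed simplices $\Delta$ the map $(b,y)\mapsto\varphi_b(y)$ is affine. Fix $b$. Almost every $y$ is an interior point, in $S^4$, of each slice $\Delta_b$ that contains it. For such $y$, the vertical derivative equals $d\varphi_b(y)$ on every simplex containing $(b,y)$. These simplices cover a neighborhood of $(b,y)$.
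\end{proof}

\begin{construction}\label{con:metric}
Combine the round metrics of the trivializations by means of the $\rho_\alpha$. This gives measurable metrics $g_b$ on the fibers. In each trivialization they are uniformly equivalent to the round metric and depend continuously on $b$ in measure. We may assume that $g_{b_0}$ is round for one point $b_0$.

Take $p>2$ close to $2$, as specified in Appendix~\ref{app:A}, and let $1/q=1/p-1/4$. On each fiber put
\[
\Omega^0=W^{1,q},\qquad \Omega^1=\{a\in L^q(\Lambda^1):da\in L^p\},\qquad\Omega^\pm=L^p(\Lambda^\pm_{g_b}).
\]
Bi-Lipschitz maps commute with $d$. By Lemma~\ref{lem:measure} and the density of continuous forms, these spaces form Banach bundles over $B$. Note that $q>4$, so $\Omega^0$ consists of continuous functions. Let $\Omega^0_s\subset\Omega^0$ consist of those which vanish at $s(b)$.

Let $F$ be a vector bundle on $E_S$, with a continuous family $A$ of fiberwise connections of class $\Omega^1$. Choose a morphism $R\colon L^q(\Lambda^1\otimes F)\to\Omega^0(F)$ such that $Rd_A-1$ is compact. By Lemma~\ref{lem:Fred},
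\[
\cD_A^\pm=(R,d_A^\pm)\colon\Omega^1(F)\longrightarrow\Omega^0(F)\oplus\Omega^\pm(F)
\]
is Fredholm. We write $\ind^\pm(F)$ for its index bundle on $S$.
\end{construction}

\begin{proposition}\label{prop:index}
There is a characteristic class $\tau=2+\tau_4+\tau_6+\cdots$, with $\tau_j\in H^j(\BSPL(4))$, such that for every complex vector bundle $F$ on $E_S$,
\begin{equation}\label{eq:index}
\ch F=y_0+y_1x\quad\Longrightarrow\quad\ch\ind^+(F)=-y_0-y_1\tau(\xi).
\end{equation}
Moreover, $\tau(\xi)+\tau(\bar\xi)=\cL(\xi)$.
\end{proposition}
\begin{proof}
The map $\ind^+\colon K^0(E_S)\to K^0(S)$ is $K^0(S)$-linear and natural in $S$. Rationally its source is free on $1$ and the class $\theta\in K^0(E)\otimes\Q$ with $\ch\theta=x$. Lemma~\ref{lem:untwisted} gives $\ind^+(1)=-1$. So \eqref{eq:index} holds with $\tau(\xi)=-\ch\ind^+(\theta)$, and this class is natural in $\xi$. On the round sphere the index is $2c_2(F)-\operatorname{rank}F$ \cite{AHS}, so $\tau_0=2$. We have $\tau_2=0$ by \eqref{eq:low}.

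Reversing the orientation exchanges $\ind^+$ and $\ind^-$ and changes the sign of $x$. Therefore
\[
\tau(\xi)+\tau(\bar\xi)=\ch\bigl(\ind^-(\theta)-\ind^+(\theta)\bigr).
\]
If $B$ is a closed oriented smooth manifold of even dimension, the right side is $\cL(\xi)$ by Theorem~\ref{thm:TH} and Lemma~\ref{lem:sign}. Such $B$ detect rational cohomology in even degrees.
\end{proof}

\subsection{The fundamental class}
From now on $B$ is a closed, oriented, connected and simply connected smooth manifold with a smooth triangulation. Put $G=SU(3)$.

\begin{construction}\label{con:moduli}
Consider triples consisting of an $SU(3)$-bundle on $E_b$ with $c_2=1$ and transition functions of class $\Omega^0$, a connection of class $\Omega^1$, and a frame at $s(b)$. Let $\cB_b$ be the space of their isomorphism classes.

This is the quotient of an affine space by the based gauge group, which acts smoothly, freely and properly. The image of $d_A$ is closed and complemented, because $Rd_A$ is Fredholm. The usual slice argument (\cite[\S4.2]{DK}, \cite{DS}) therefore makes $\cB_b$ a smooth Banach manifold, weakly equivalent to a component of the triple loop space of $G$. The group $G$ acts by changing the frame.

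The $\cB_b$ form a fiber bundle $\cB\to B$ whose changes of charts are admissible. Indeed, lift $\varphi_b$ to a Lipschitz bundle map for one value of $b$, and extend the lift to nearby $b$ by parallel transport along short geodesics. These lifts act on connections by a strongly continuous family of affine maps. There is a universal $G$-equivariant bundle $\EE$ of rank three on $\cB\times_BE$.

Let $\cZ\subset\cB$ be the zero set of the admissible section $A\mapsto F_A^+$. Along $\cZ$, its vertical derivative is
\begin{equation}\label{eq:lin}
d_A^+\colon\Omega^1(\mathfrak{su}\,\EE)/d_A\Omega^0_s(\mathfrak{su}\,\EE)\longrightarrow\Omega^+(\mathfrak{su}\,\EE).
\end{equation}
Since $Rd_A$ differs from the inclusion $\Omega^0_s\subset\Omega^0$ by a compact morphism, \eqref{eq:lin} is Fredholm with index $\ind^+(\mathfrak{su}\,\EE)+\mathfrak g$. The operators $\cD_A^+$ are defined on all of $\cB$, and $\cB$ is simply connected because $\pi_4(G)=0$. So we can orient this index bundle once and for all.
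\end{construction}

The space $\cZ$ is not compact, so we introduce a class with compact support. Embed $E$ as a subpolyhedron of some $\R^m$, with an open regular neighborhood $W$. Let $\omega\in H^5(\R^m,W)\cong H^4(E)$ correspond to $x$. The barycenter
\[
\beta\colon\cZ\to\R^m,\qquad\beta(A)=\frac1{8\pi^2}\int_{y\in E_b}y\,\tr(F_A\wedge F_A),
\]
is continuous and $G$-invariant. By Lemma~\ref{lem:proper}, the set $K=\cZ\setminus\beta^{-1}(W)$ is compact.

The next lemma is an equivariant finite-dimensional reduction, valid near all of $K$, which resembles the factorization in \cite[\S2.1]{Ma}. Its last step is a stabilization of the kind used for global Kuranishi charts~\cite{AMS}.

\begin{lemma}[Factorization]\label{lem:chart}
There are a finite-dimensional representation $V$ of $G$, an invariant open set $U\subset B\times V$, a smooth $G$-vector bundle $\cO\to U$ and an equivariant section $\sigma$ of $\cO$ with the following properties.
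\begin{enumerate}
\item The section $\sigma$ and its vertical derivative are continuous.
\item The set $\sigma^{-1}(0)$ is equivariantly homeomorphic over $B$ to an open neighborhood of $K$ in $\cZ$.
\item Along $\sigma^{-1}(0)$, the two-term complexes $d\sigma\colon V\to\cO$ and \eqref{eq:lin} are connected by continuous equivariant quasi-isomorphisms.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a point of $K$ and a trivialization of $E$ near its image in $B$. Since $p,q>2$, the slices have $C^2$ bump functions. So any $L^p$ two-form at that point extends to a $C^2$ section $v$ of the bundle of $L^p$ two-forms over the fiber of $\cB$. Replace $v$ by $\int_G\phi(g)\,g\cdot v\,dg$ for a matrix coefficient $\phi$. By the Peter--Weyl theorem this can be done with an arbitrarily small change in its value at the point, and the translates of the new section span a finite-dimensional space. Multiply these sections by a cutoff function on $B$ and project to $\Omega^+$.

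Surjectivity is an open condition and $K$ is compact. We thus obtain a representation $O$ and an equivariant linear family $\iota(o)$, $o\in O$, of admissible sections, such that
\[
\Psi(A,o)=F_A^++\iota(o)(A)
\]
has surjective vertical derivative along $K\times0$.

In a slice chart centered at $A$, the derivatives $d_A^+$ at the center form a Fredholm morphism as $b$ varies. This is because $\cD_A^+$ and $Rd_A$ are Fredholm and $d_A^+d_A$ is compact. So Lemma~\ref{lem:IFT} applies. Near $K\times 0$, the space $Y=\Psi^{-1}(0)$ has charts over $B$ modeled on open subsets of $B\times\R^k$, with admissible changes of charts. The projection $Y\to O$ has zero set $\cZ$ near $K$. Along this set, its vertical derivative is quasi-isomorphic to \eqref{eq:lin}.

Choose finitely many compactly supported functions on $Y$, with continuous vertical derivatives, which embed a compact neighborhood of $K$ fiberwise in a Euclidean space. Approximate them, together with their vertical derivatives, by $G$-finite functions as above. After shrinking $Y$, we get an equivariant fiberwise $C^1$ embedding of $Y$ as a closed subset of an invariant open set $U\subset B\times V$. We may assume that $Y\to O$ is the restriction of a linear map $\sigma_2\colon V\to O$.

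After shrinking $U$, extend the vertical normal bundle of $Y$ to a smooth $G$-bundle $\cN$ on $U$. Locally $Y$ is a graph. So it is locally the zero set of a section of $\cN$ with continuous vertical derivative, and we can make this derivative along $Y$ as close as we like to the quotient map $V\to\cN$. Patch these sections and average over $G$. The result $\sigma_1$ vanishes on $Y$ and is fiberwise transverse there. Its zero set is therefore $Y$ once $U$ is small enough. Put $\cO=\cN\oplus O$ and $\sigma=(\sigma_1,\sigma_2)$.
\end{proof}

\begin{construction}
Orient $V$. By Lemma~\ref{lem:chart}(3), the orientation of the index bundle orients $\cO$ along $\sigma^{-1}(0)$, and hence on $U$ after shrinking. Extend $\beta$ to an invariant continuous map on $U$. The \emph{instanton class} is
\[
\Theta=\sigma^*\Th(\cO)\cdot\beta^*\omega\in H_G^*(U,U\setminus K),
\]
where $\Th$ denotes the Thom class. This group is a module over $H_G^*(K)$.
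\end{construction}

\begin{remark}
In the language of \cite[\S2.2]{Ma}, integration against $\sigma^*\Th(\cO)$ is the counit of the shriek adjunction for $\cZ\to B$, with rational coefficients. We will only use it in this elementary form. Its compatibility with base change is the naturality of the Thom class.
\end{remark}

\section{Equivariance and reducible instantons}

\subsection{The reducible locus}
Let $T=\{\operatorname{diag}(t,t,t^{-2})\}\subset G$, and let $H=S(U(2)\times U(1))$ be its normalizer. Then $T$ is central in $H$ and $H/T=SO(3)$.

\begin{lemma}
The stabilizer of a point of $\cZ$ is finite or conjugate to $T$. The quotient $\cZ^T/H$ is the fiberwise moduli space of $SU(2)$-instantons of charge one.
\end{lemma}
\begin{proof}
A parallel automorphism which is not scalar splits off a line bundle. By Lemma~\ref{lem:untwisted}, an anti-self-dual connection on a line bundle is trivial. The complement is an $SU(2)$-instanton with $c_2=1$, and for the same reason it cannot split further.
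\end{proof}

Shrink $U$ so that all its stabilizers are finite or conjugate to $T$. Then $H/T$ acts freely on $U^T$. The quotient $U_0=U^T/H$ is a smooth manifold with a submersion to $B$, and it contains $K_0=K^T/H$. The locus $G\cdot U^T\cong G\times_HU^T$ is a closed submanifold of $U$. Let $N$ be its normal bundle, restricted to $U^T$.

Write $\cO|_{U^T}=\cO^T\oplus\cO^{\mov}$, where $T$ acts trivially on the first summand and without fixed vectors on the second. Give $N$ and $\cO^{\mov}$ the complex structures for which $T$ has positive weights. This orients $U_0$ and $\cO^T$. Over $U^T$ the section $\sigma$ takes values in $\cO^T$, so
\begin{equation}\label{eq:restrict}
\Theta|_{U^T}=\Theta_0\cdot\eu(\cO^{\mov}),\qquad\Theta_0=\sigma^*\Th(\cO^T)\cdot\beta^*\omega\in H^*(U_0,U_0\setminus K_0).
\end{equation}

Over $\cZ^T$ the universal bundle splits as $\EE=\EE'\oplus L$. The line bundle $L$ is pulled back from $BH$, since it is fiberwise flat and framed. Put $h=c_1(L)$, so that $H_H^*(K^T)=H^*(K_0)[h]$. The bundle $\mathfrak{su}\,\EE'$ descends to $E_{K_0}$, and we define $u\in H^4(K_0)$ by
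\begin{equation}\label{eq:u}
c_2(\EE')-\tfrac14h^2=-\tfrac14p_1(\mathfrak{su}\,\EE')=u+x.
\end{equation}
Regard $H^*(B)[u]$ as a polynomial ring which maps to $H^*(K_0)$, and define
\[
\lambda\colon H^*(B)[u]\to\Q,\qquad\lambda(y)=\int_{U_0}y\,\Theta_0.
\]

\begin{lemma}[Degree one]\label{lem:degree}
For $y\in H^*(B)$ we have $\lambda(y)=\pm\int_By$.
\end{lemma}
\begin{proof}
By \eqref{eq:index}, the $T$-fixed part of \eqref{eq:lin} has index $5-1+\dim H=8$. So the degree of $\Theta_0$ equals the fiber dimension of $U_0\to B$. Its fiber integral lies in $H^0(B)=\Q$, and we may compute it over $b_0$.

On the round sphere, the $SU(2)$-instantons of charge one are regular and form an open $5$-ball. As an instanton approaches a boundary point of this ball, its curvature density converges to the point mass at the corresponding point of $S^4$ \cite{AHS}, \cite[\S3.4]{DK}. Hence $\sigma|_{U^T}$ is transverse over $b_0$. Its zero set in $U_0$ is an open part of the ball which contains the support of $\beta^*\omega$. Its orientation extends to the whole ball, because the index bundle is oriented on all of $\cZ$. Finally, $\beta$ extends to the closed ball, and on the boundary it is the inclusion $E_{b_0}\subset W$. The fiber integral is therefore $\pm\int_{E_{b_0}}x=\pm1$.
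\end{proof}

\subsection{Vanishing of the residues}
Introduce the power series
\[
f(u)=2\cos\sqrt u=2-u+\tfrac1{12}u^2-\cdots,\qquad
f_1(u,e)=\frac{f(u+e)-f(u)}e=-1+\tfrac1{12}(2u+e)-\cdots.
\]
Define $n_j\in H^*(B)[u]$, of degree $2j$, by
\begin{equation}\label{eq:n}
\sum_jn_j=-f(u)-f_1(u,e)\,\tau(\xi).
\end{equation}
The first terms are
\begin{equation}\label{eq:n2}
n_0=n_1=0,\qquad n_2=\tfrac23(u-u_0),\qquad\text{where }u_0=\tfrac14e-\tfrac32\tau_4.
\end{equation}
Let $I\subset H^*(B)[u]$ be the ideal generated by the $n_j$.

\begin{lemma}\label{lem:normal}
There are generators $r_1,r_2,\dots$ of $I$ such that, on $K^T$,
\[
\frac{\eu(\cO^{\mov})}{\eu(N)}=1+\sum_{j\ge1}r_jh^{-j}.
\]
\end{lemma}
\begin{proof}
We have $N=V^{\mov}/(\mathfrak g/\mathfrak h)$. The moving part of $\mathfrak{su}\,\EE$ is $\EE'\otimes L^{-1}$, on which $T$ has weight $3$. By Lemma~\ref{lem:chart}(3), the summands of $N$ and $\cO^{\mov}$ of any other weight are isomorphic over $K^T$, and
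\[
N-\cO^{\mov}=\ind^+(\EE'\otimes L^{-1}).
\]
Put $w=-\frac32h$. By \eqref{eq:u} and the relation $x^2=ex$,
\[
\ch(\EE'\otimes L^{-1})=\exp(w)f(u+x)=\exp(w)\bigl(f(u)+f_1(u,e)x\bigr).
\]
Apply \eqref{eq:index} to compact approximations of the Borel construction of $K^T$. This gives $\ch(N-\cO^{\mov})=\exp(w)\sum_jn_j$. So the summands of weight $3$ have equal rank. If their Chern roots are $w+\alpha_i$ and $w+\alpha_i'$ respectively, then $\sum_i(\alpha_i^j-\alpha_i'^{\,j})=j!\,n_j$. Consequently
\[
\frac{\eu(\cO^{\mov})}{\eu(N)}=\prod_i\frac{1+\alpha'_i/w}{1+\alpha_i/w}=\exp\Bigl(\sum_{j\ge1}(-1)^j(j-1)!\,n_jw^{-j}\Bigr).
\]
The coefficient $r_j$ of $h^{-j}$ is a nonzero multiple of $n_j$, plus a polynomial without constant term in $n_1,\dots,n_{j-1}$. Hence the $r_j$ generate $I$.
\end{proof}

\begin{proposition}\label{prop:residue}
The functional $\lambda$ vanishes on $I$.
\end{proposition}
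\begin{proof}
Let $\gamma\in H_G^*(K)$. Remove from $U$ an open invariant tubular neighborhood of $G\cdot U^T$, and divide by $G$. The result is an oriented orbifold with boundary $S(N)/H$. It carries the compactly supported class $\gamma\Theta$, so Stokes' theorem gives
\[
\int_{S(N)/H}\gamma\,\Theta=0.
\]
The map $S(N)/H\to U_0$ is a bundle of weighted projective spaces. Integration over its fibers is given by the residue formula~\cite{Ka}: up to a universal nonzero constant, one divides by $\eu(N)$ and takes the coefficient of $h^{-1}$. By \eqref{eq:restrict} and Lemma~\ref{lem:normal}, the coefficient of $h^{-1}$ in
\begin{equation}\label{eq:res}
\int_{U_0}\gamma|_{K^T}\cdot\Bigl(1+\sum_{j\ge1}r_jh^{-j}\Bigr)\Theta_0
\end{equation}
is therefore zero.

We have $c_3(\EE)=h\,c_2(\EE')$ and $c_2(\EE)=c_2(\EE')-h^2$ over $K^T$. By \eqref{eq:u}, the classes $\pi_!c_3(\EE)$ and $s^*c_2(\EE)$ in $H_G^*(K)$ restrict to $h$ and $u+e-\frac34h^2$. So for every $y\in H^*(B)[u]$ and $j\ge1$, some $\gamma$ restricts to $yh^{j-1}$. For this $\gamma$, the coefficient of $h^{-1}$ in \eqref{eq:res} is $\lambda(yr_j)$.
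\end{proof}

\subsection{Comparison to linear and topological bundles}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \eqref{eq:n2}, $u-u_0\in I$. Hence the class $n_j(u_0)\in H^*(B)$, obtained by substituting $u_0$ for $u$, lies in $I$. Lemma~\ref{lem:degree} and Proposition~\ref{prop:residue} give $\int_By\,n_j(u_0)=0$ for all $y\in H^*(B)$. By Poincar\'e duality $n_j(u_0)=0$, and \eqref{eq:n} becomes
\begin{equation}\label{eq:tau}
\tau=-\frac{f(u_0)}{f_1(u_0,e)}.
\end{equation}

Every rational homology class of $\BSPL(4)$ of degree at least $4$ has a multiple represented by a closed oriented smooth manifold $B$. By surgery we can make $B$ connected and simply connected. Thus \eqref{eq:tau} holds in the cohomology of $\BSPL(4)$.

By \eqref{eq:low}, $u_0$ is a linear combination of $e$ and $p_1$. So every component of $\tau$ is a polynomial in $e$ and $p_1$. By Proposition~\ref{prop:index} the same is true of every $L_i$, and hence of every $p_i$. These polynomials are determined by restriction to $H^*(BSO(4))=\Q[e,p_1]$, where $p_2=e^2$ and $p_i=0$ for $i>2$.
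\end{proof}

\begin{remark}
For a vector bundle, \eqref{eq:tau} can be checked directly. In that case $\tau=\hat A\cdot\ch S^+$, where $S^\pm$ are the half-spin bundles. One finds $u_0=c_2(S^+)$ and $u_0+e=c_2(S^-)$, and \eqref{eq:tau} is the classical identity $\hat A\cdot(\ch S^+-\ch S^-)=e$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The map $\Top(4)/O(4)\to\Top/O$ is $5$-connected \cite[Theorem 8.7A]{FQ}. So $\Top(4)/O(4)$ is $2$-connected and has finite homotopy groups in degrees at most $4$.

Suppose that the homomorphism in the theorem is an isomorphism for $k=1,2,3$. By \eqref{eq:Morlet}, the map $\PL(4)/O(4)\to\Top(4)/O(4)$ is then an isomorphism on rational homotopy groups in degrees at most $7$. Hence $\Top(4)/\PL(4)$ is simply connected and rationally $7$-connected. By the Serre spectral sequence, $H^8(\BSTop(4))\to H^8(\BSPL(4))$ is injective. But $p_2-e^2$ is nonzero in the source by \eqref{eq:GRW}, and zero in the target by Theorem~\ref{thm:A}.
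\end{proof}

\appendix

\section{The anti-self-duality operator}\label{app:A}

\subsection{The Fredholm property}
For a single fiber, the analysis below is that of \cite{DS}. We go through it in order to control the dependence on $b$.

In a trivialization, let $d_0^\pm$ denote the operators of the round metric. The $g_b$-anti-self-dual forms are the graph of a measurable bundle map $\mu_b\colon\Lambda^-\to\Lambda^+$. It is continuous in measure as a function of $b$, and $\|\mu_b\|_\infty\le\kappa<1$. We may identify $d^+$ with $d_0^+-\mu_bd_0^-$.

The operator $d_0^+$ is an isomorphism from the coclosed $1$-forms of class $W^{1,p}$ onto $L^p(\Lambda^+)$. The singular integral operator $S_0=d_0^-(d_0^+)^{-1}$ is an isometry on $L^2$ by Stokes' theorem. By interpolation, $\kappa\|S_0\|_{L^p}<1$ for $p$ near $2$. We choose $p$ so that this holds in every trivialization, for both orientations, and also for the analogous operator on $\R^4$. The last condition gives
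\begin{equation}\label{eq:elliptic}
\|\nabla a\|_p\le C\bigl(\|d^*a\|_p+\|d_0^+a-\mu_bd_0^-a\|_p\bigr)
\end{equation}
for compactly supported $a$ in a stereographic chart, uniformly in $b$.

\begin{lemma}\label{lem:untwisted}
There are morphisms $R_0\colon L^q(\Lambda^1)\to\Omega^0_s$ and $P\colon\Omega^+\to\Omega^1$ such that
\[
(R_0,d^+)\colon\Omega^1\to\Omega^0_s\oplus\Omega^+
\]
is an isomorphism with inverse $(v,\eta)\mapsto dv+P\eta$. The morphism $P$ is compact as a map to $L^4(\Lambda^1)$, and $R_0$ extends to a morphism $L^4\to W^{1,4}$.
\end{lemma}
\begin{proof}
In a trivialization, $d^+=(1-\mu_bS_0)d_0^+$. The Neumann series gives a strongly continuous inverse of the first factor. Hence $\ker d^+=d\Omega^0$, and $P_\alpha=(d_0^+)^{-1}(1-\mu_bS_0)^{-1}$ is a right inverse of $d^+$. It is compact as a map to $L^4$ by Rellich's theorem. Let $R_\alpha$ be the round operator $\Delta^{-1}d^*$, normalized to vanish at $s(b)$. Put $R_0=\sum\rho_\alpha R_\alpha$ and $P=(1-dR_0)\sum\rho_\alpha P_\alpha$.
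\end{proof}

Every vector bundle $F$ on $E_S$ is isomorphic to the image of a projection $\Pi$ in a trivial bundle, where the entries of $\Pi$ are continuous sections of $\Omega^0$. We can then take $d_A=\Pi d$ and $R=\Pi R_0$.

\begin{lemma}\label{lem:Fred}
The morphism $\cD_A^+$ is Fredholm, and its index depends only on $F$. Both statements remain true, with the same index, if we add to $d_A^+$ a morphism which factors through the inclusion $\Omega^1(F)\to L^4(\Lambda^1\otimes F)$. The same holds for $\cD_A^-$.
\end{lemma}
\begin{proof}
By adding a complement we may assume that $F$ is trivial, so that $d_A=d+A$. The morphisms
\[
v\mapsto Av\in L^q,\qquad v\mapsto F_A^+v\in L^p,\qquad\eta\mapsto A\wedge P\eta\in L^p
\]
are compact. For the first two this follows from the Arzel\`a--Ascoli theorem, and for the third from Lemma~\ref{lem:untwisted}. Put $J(v,\eta)=d_Av+P\eta$. Modulo compact morphisms,
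\[
(R_0,d^+)J=\begin{pmatrix}1&0\\ *&1\end{pmatrix},\qquad\cD_A^+J=\begin{pmatrix}1&*\\0&1\end{pmatrix}.
\]
So $J$ is Fredholm, and hence so is $\cD_A^+$.

The choices of $A$, $R$ and the metric are convex, so they do not affect the index. The parametrix is given by the same formula for all $p$, so the index is independent of $p$ by Remark~\ref{rem:regular}.

Composing with $J$ also shows that the inclusion $\Omega^1\to L^4$ agrees with $d_AR_0$ modulo compact morphisms. Take $R=R_0$. Modulo compact morphisms, the perturbation in the statement then multiplies $\cD_A^+$ by a triangular matrix with identity diagonal. This proves the second claim for $R=R_0$, and the same argument applies to $R=\Pi R_0$ on a summand. These are the choices of $R$ for which we assert and use it.
\end{proof}

\subsection{Comparison to the signature operator}

\begin{theorem}[Teleman \cite{Te}, Hilsum \cite{Hi}]\label{thm:TH}
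Let $B$ be a closed oriented smooth manifold of even dimension, and let $T_\pi$ be the vertical tangent microbundle of $E\to B$. The signature operators $D=d+d^*$ on the $L^2$-forms of the fibers define a class in $KK(C(E),C(B))$. For a complex vector bundle $F$ on $E$, the resulting index satisfies
\[
\ch\ind(D_F)=\pi_!\bigl(\ch F\cdot\cL(T_\pi)\bigr).
\]
\end{theorem}

This is the PL case of the signature theorem for Lipschitz fiber bundles. Hilsum shows that the Kasparov product of the fiberwise class with the signature class of $B$ is the signature class of $E$. Teleman computes the Chern characters of the latter two classes in terms of $L$-classes. Pairing with $F\otimes\pi^*F'$, for all bundles $F'$ on $B$, gives the formula.

\begin{lemma}\label{lem:sign}
We have $\ind(D_F)=\ind^-(F)-\ind^+(F)$.
\end{lemma}
\begin{proof}
Take $\Pi$ to be a PL map from $E$ to the matrices, followed by a smooth retraction onto the projections. Then $d\Pi$ is bounded, and it is continuous in measure as in Lemma~\ref{lem:measure}. Let $S_g=d^-P\colon\Omega^+\to\Omega^-$. It is an isomorphism, on $L^2$ as well as on $L^p$, and $d^-=S_gd^+$. Applying this identity to $\Pi P\eta$ gives
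\[
[S_g,\Pi]\eta=(d\Pi\wedge P\eta)^--S_g(d\Pi\wedge P\eta)^+.
\]
So the commutator is compact on both spaces, and $\Pi S_g\Pi$ is Fredholm with parametrix $\Pi S_g^{-1}\Pi$. By Remark~\ref{rem:regular}, it has the same index on $L^2$ and on $L^p$. For $a\in\Omega^1(F)$ and $d_A=\Pi d$ we have
\[
d_A^-a=\Pi S_g\,d_A^+a+\Pi S_g(d\Pi\wedge a)^+.
\]
Lemma~\ref{lem:Fred} now gives $\ind^-(F)=\ind^+(F)+\ind(\Pi S_g\Pi)$.

It remains to reduce $D$ to the middle degree, as in \cite{CST}. The kernel of $D$ is the trivial bundle $H^0\oplus H^4$, so we may replace $D$ by its phase $D'$. Let $\epsilon$ be the involution which is $+1$ in degrees $0$ and $3$ and on exact $2$-forms, and $-1$ in degrees $1$ and $4$ and on coexact $2$-forms. It anticommutes with $D'$ and with the signature grading. In degree $2$ it has off-diagonal entries $S_g$ and $S_g^{-1}$, and in the other degrees it commutes with functions. So $D'\cos t+\epsilon\sin t$ is a homotopy of Kasparov modules from $D'$ to the sum of $S_g$ and a degenerate module.
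\end{proof}

\subsection{Properness}

\begin{lemma}\label{lem:proper}
The set $K=\cZ\setminus\beta^{-1}(W)$ is compact.
\end{lemma}
\begin{proof}
Take a sequence $A_n$ in $K$, over points $b_n\to b$, and work in one trivialization. The forms $\tr(F_{A_n}\wedge F_{A_n})/8\pi^2$ are probability measures, uniformly comparable to the round energy densities. We may assume that they converge weakly to a measure $\nu$.

Each $A_n$ is locally gauge equivalent to a connection of class $W^{1,p}$: on a small ball its rescaled $L^q$-norm is small, and the implicit function theorem gives a Coulomb gauge. So Uhlenbeck's theorem~\cite{Uh} applies. On a ball with small energy, rescaled to unit size, it gives a $W^{1,p}$ gauge with $d^*a=0$ and $\|a\|_{W^{1,2}}\le C\|F\|_2$. For a cutoff function $\chi$, the equation and \eqref{eq:elliptic} give
\[
\|\nabla(\chi a)\|_p\le C\bigl(\|a\|_4\|\chi a\|_q+\|a\|_p\bigr).
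\]
The first term on the right can be absorbed. Hence $\|a\|_{W^{1,p}}\le C\|F\|_2$ on a smaller ball, uniformly in $n$.

Suppose that $\nu$ has an atom at $y$. Given $\delta>0$, choose $r$ with $\nu(\{0<|z-y|\le4r\})<\delta$, and rescale so that $r=1$. For large $n$, the local gauges on the surrounding annulus have almost constant transition functions. As in \cite[\S4.4]{DK}, they patch to a gauge on $\{1<|z-y|<2\}$ with $W^{1,p}$-norm at most $C\sqrt\delta$. Cut off the connection there and extend it trivially to the outside. The Chern--Weil formula shows that $\nu(\{y\})$ is within $C\delta$ of an integer. As $\delta$ is arbitrary, $\nu$ is the point mass at $y$. Then $\beta(A_n)\to y\in W$, which is impossible.

So $\nu$ has no atoms, and finitely many balls of small energy cover the sphere. After passing to a subsequence, the local forms $a_n$ converge to some $a$, weakly in $W^{1,p}$ and strongly in $L^{2p}$. Since $\mu_{b_n}\to\mu_b$ boundedly and in measure, $a$ solves the equation for $b$. Subtracting the two equations shows that $(d_0^+-\mu_{b_n}d_0^-)(a_n-a)\to0$ in $L^p$. By \eqref{eq:elliptic}, $a_n\to a$ in $W^{1,p}$ on smaller balls. The transition functions and the frames also converge along a subsequence. Thus a subsequence of $A_n$ converges in $\cZ$, and $K$ is closed in $\cZ$.
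\end{proof}

\section{Recollection: strongly continuous families}\label{app:B}

The families in \cite{Ma} are continuous in the operator norm, and ours are not. We record the standard facts which make up for this.

\subsection{Index bundles}
A \emph{Banach bundle} over a compact metrizable space $S$ is a locally trivial family of Banach spaces with strongly continuous transition functions. A \emph{morphism} is a strongly continuous family of bounded operators. It is \emph{compact} if it takes bounded subsets of the total space to relatively compact ones; this is collective compactness in the sense of \cite{An}. Compact morphisms form an ideal. A morphism is \emph{Fredholm} if it is invertible modulo this ideal.

\begin{lemma}\label{lem:open}
If a Fredholm morphism $D$ is surjective at a point $0\in S$, then near that point it has a right inverse which is a morphism, and its kernels form a vector bundle.
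\end{lemma}
\begin{proof}
Work in a local trivialization. After adding a constant compact operator to a parametrix $Q$, we have $DQ=1+C$ with $C$ compact and $C_0=0$. Strong convergence is uniform on compact sets, so $\|C_t^2\|\to0$ as $t\to0$. Hence $Q'=Q(1-C)(1-C^2)^{-1}$ is a right inverse near $0$.

The projection $\Pi=1-Q'D$ onto the kernel is a compact morphism. So $(\Pi_t-\Pi_0)\Pi_t$ and $(\Pi_t-\Pi_0)\Pi_0$ tend to zero in norm. It follows that $\Pi_t$ maps $\ker D_0$ isomorphically onto $\ker D_t$ for $t$ near $0$.
\end{proof}

The index bundle is now defined as usual, by adding a trivial bundle to the source so as to make $D$ surjective. It is natural, homotopy invariant, and additive under sums and composites.

\begin{remark}\label{rem:regular}
Suppose that $D$ and a parametrix extend to larger Banach bundles, in which the given ones are dense, and that the remainders $C$ are still compact. Then the index is unchanged. Indeed, $1+C$ has index zero on both spaces. Passing to the larger space can only enlarge its kernel and shrink its cokernel, so its kernel stays the same. Hence the kernel of $D$ stays the same, and this also applies after $D$ has been made surjective.
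\end{remark}

\subsection{Some calculus over a topological base}
Let $X$ and $X'$ be Banach spaces. A map from an open subset of $B\times X$ to $X'$ is \emph{admissible} if it is continuous and fiberwise $C^2$, and its first two vertical derivatives are locally bounded. Composites of admissible maps are admissible. Difference quotients converge locally uniformly, so the first vertical derivative is strongly continuous.

\begin{lemma}\label{lem:IFT}
Let $\Psi$ be admissible with $\Psi(b_1,0)=0$. Suppose that $b\mapsto d\Psi_b(0)$ is a Fredholm morphism which is surjective at $b_1$. Then there is a linear map $\ell\colon X\to\R^k$ such that $(b,z)\mapsto(b,\Psi_b(z),\ell z)$ has an admissible inverse near $(b_1,0)$.
\end{lemma}
\begin{proof}
Choose $\ell$ to be an isomorphism on $\ker d\Psi_{b_1}(0)$, and put $\Phi_b=(\Psi_b,\ell)$. By Lemma~\ref{lem:open}, $D_b=d\Phi_b(0)$ has a bounded and strongly continuous inverse for $b$ near $b_1$. For $(b,y)$ near $(b_1,0)$, the bound on the second derivative makes
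\[
z\longmapsto z-D_b^{-1}(\Phi_b(z)-y)
\]
a uniform contraction of a fixed small ball. Its fixed point depends continuously on $(b,y)$. Differentiating the identity $\Phi_b(z)=y$ twice in $y$ gives the required bounds.
\end{proof}

\end{document}
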